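\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\RZ}{RZ}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
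\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Finiteness of the $u$-invariant]{Finiteness of the $u$-Invariant over Henselian Local Rings of Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for sums of homogeneous forms over a finitely generated extension $F$ of the fraction field of a noetherian henselian local domain $A$. There is no restriction on the dimension of $A$ or on the transcendence degree of $F$. For excellent $A$, we deduce that $F$ has finite $u$-invariant as soon as the function fields of each given dimension over the residue field have bounded $u$-invariants. In particular, $\C((x_1,\dots,x_n))$ and the fraction field of $\Z_p[[x_1,\dots,x_n]]$ have finite $u$-invariant for all $n$ and all $p$. We also show that over these fields, and over all function fields of $p$-adic varieties, any system of forms in sufficiently many variables has a non-trivial zero, and the index of a Brauer class is bounded in terms of its period.
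\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical Overview}

The $u$-invariant $u(F)$ of a field $F$ of characteristic different from $2$ is the supremum of the dimensions of anisotropic quadratic forms over $F$. The classical way to bound it is the theory of $C_i$-fields of C.\ Tsen and S.\ Lang. A field is $C_i$ if every form of degree $e$ in more than $e^i$ variables has a non-trivial zero. If $k$ is $C_i$, then extensions of $k$ of transcendence degree $d$ are $C_{i+d}$ by \cite{Lang} and \cite{Nag}, and $k((t))$ is $C_{i+1}$ by \cite{Gre}. Two natural classes of fields are not covered by this theory. \smallskip

The first consists of function fields over a general complete discretely valued field. The field $\Q_p$ is not $C_i$ for any $i$ by \cite{AK}, and the finiteness of $u(\Q_p(t))$ for odd $p$ was only obtained after the work of D.\ Saltman \cite{Sal}, by A.\ Merkurjev and by D.\ Hoffmann and J.\ Van Geel \cite{HV}. The exact value $8$ was found by R.\ Parimala and V.\ Suresh \cite{PS1}. D.\ Harbater, J.\ Hartmann and D.\ Krashen \cite{HHK1} then used patching to treat function fields of {\it curves} over any complete discretely valued field of residue characteristic different from $2$. They bound the $u$-invariant in terms of the $u$-invariants of function fields over the residue field. Their method is closely tied to a local-global principle for isotropy, see \cite{CPS} and, in the language of Berkovich spaces, \cite{Meh}. Curves in residue characteristic $2$ are treated in \cite{PS2} and \cite{PS3}. In higher dimension, D.\ Leep \cite{Leep} proved that $u(\Q_p(t_1,\dots,t_d))=2^{d+2}$. His argument rests on a theorem of D.\ R.\ Heath-Brown \cite{HB} about {\it systems} of quadratic forms over $p$-adic fields and on Springer's theorem about extensions of odd degree. It does not apply to a general residue field, or to forms of higher degree. \smallskip

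The second class consists of fraction fields of complete local rings. M.\ D.\ Choi, Z.\ D.\ Dai, T.\ Y.\ Lam and B.\ Reznick \cite{CDLR} showed that $u(\C((x,y)))=4$, and general two-dimensional rings were studied in \cite{COP}, \cite{HHK2} and \cite{Hu}. One expects that $u(\C((x_1,\dots,x_n)))=2^n$. However, as far as we know, even the finiteness of this number has been open for every $n\geq 3$; see \cite{Hu} for a discussion. \smallskip

A basic obstacle in higher dimension is that the local-global principle for isotropy cannot be expected in the form in which it holds for curves. For instance, A.\ Auel and V.\ Suresh \cite{AS} construct anisotropic, locally isotropic quadratic forms of dimension $2^d$ over function fields of complex varieties of dimension $d\geq 2$.

\subsection{Our results}

We show that a local-global principle does hold in every dimension, provided that one adds together sufficiently many locally isotropic forms. For integers $n\geq 1$ and $e\geq 2$, we put
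\[
M(n,e)=n^2\binom{e(n-1)+1}{n-1}.
\]

\begin{thm}\label{intro-1} (Theorem~\ref{local-global}) Let $A$ be a noetherian henselian local domain that is not a field, let $F$ be a finitely generated extension of $\Frac(A)$, and put $n=\dim A+\trdeg(F/\Frac(A))$. Let $\Phi_1,\dots,\Phi_M$ be smooth forms (see Definition~\ref{def-forms}) of degree $e\geq 2$ over $F$, in disjoint sets of variables, with $M\geq M(n,e)$. Suppose that each $\Phi_j$ has a non-trivial zero over the henselization of $F$ at every valuation ring $V$ with $A\subset V\subsetneq F$. Then $\Phi_1+\dots+\Phi_M$ has a non-trivial zero over $F$.
\end{thm}

For a field $E$, we denote by $\phi_e(E)$ the supremum of the numbers of variables of anisotropic diagonal forms of degree $e$ over $E$. Thus $\phi_2(E)=u(E)$ if the characteristic is not $2$. Theorem~\ref{intro-1} leads to the following finiteness theorem.

\begin{thm}\label{intro-2} (Theorem~\ref{tame} and Theorem~\ref{wild}) Let $A$ be an excellent henselian local domain that is not a field, and let $k$ be its residue field. Let $F$ be an extension of $\Frac(A)$ of finite transcendence degree, and put $n=\dim A+\trdeg(F/\Frac(A))$. Let $e\geq 2$, and suppose that $\phi_e(E)\leq \phi<\infty$ for all extensions $E/k$ of transcendence degree at most $n-1$. Then
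\begin{itemize}\itemsep0.4em
\item $\phi_e(F)$ is bounded by a constant that depends only on $n$, $e$ and $\phi$.
\item If $e$ is invertible in $k$, then $\phi_e(F)<(\phi+1)\,e^n\prod_{j=1}^n M(j,e)$.
\end{itemize}
\end{thm}

\begin{cor}\label{intro-3} (Corollary~\ref{u-invariant}) Let $A$, $k$, $F$ and $n$ be as in Theorem~\ref{intro-2}.
\begin{itemize}\itemsep0.4em
\item If $\operatorname{char}k\neq 2$ and $u(E)\leq u$ for all extensions $E/k$ of transcendence degree at most $n-1$, then $u(F)<(n!)^2\,2^{n^2}(u+1)$.
\item If $\operatorname{char}k=2$, $\operatorname{char}F=0$ and $[k:k^2]<\infty$, then $u(F)<\infty$.
\end{itemize}
\end{cor}

When $A$ is a discrete valuation ring, this extends the finiteness statements of \cite{HHK1} and \cite{PS3} from curves to varieties of any dimension. It also shows that the fraction fields of
\[
\C[[x_1,\dots,x_n]],\qquad \C\{x_1,\dots,x_n\},\qquad \Z_p[[x_1,\dots,x_n]]
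\]
have finite $u$-invariant for all $n$ and all $p$, including $p=2$. \smallskip

We say that a field is {\it strongly Brauer} if, for all $e$ and $d$, the invariant $\phi_e$ is bounded on its extensions of transcendence degree at most $d$. Every $C_i$-field is strongly Brauer.

\begin{cor}\label{intro-4} (Corollary~\ref{brauer}) Let $A$, $k$ and $F$ be as in Theorem~\ref{intro-2}, and suppose that $k$ is strongly Brauer. Then
\begin{itemize}\itemsep0.4em
\item $F$ is strongly Brauer.
\item For all $s$ and $e$, there is an integer $N$ such that any $s$ forms of positive degree at most $e$ in at least $N$ variables over $F$ have a common non-trivial zero.
\item For each prime $\ell\neq\operatorname{char}F$, there is an integer $c$ such that $\operatorname{ind}(\alpha)$ divides $\operatorname{per}(\alpha)^c$ for all $\ell$-primary classes $\alpha\in\operatorname{Br}(F)$.
\end{itemize}
\end{cor}

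For $F=\Q_p$, the second assertion is a theorem of R.\ Brauer \cite{Bra}. We are not aware of an earlier proof even for $F=\Q_p(t)$. The first assertion can be iterated, so the corollary also covers function fields over higher local fields and over $\Q_p((x_1,\dots,x_n))$.

\begin{rmk} We settle the question of finiteness, but not that of the exact value. For example, our method gives $u(\C((x,y,z)))\leq 809$ (see Remark~\ref{three-variables}), while the expected value is $8$. In the cases covered by \cite{HHK1} or \cite{Leep}, their bounds are much better than ours.
\end{rmk}

\subsection{Ideas of the main proofs}

We use neither patching nor resolution of singularities. The proof of Theorem~\ref{intro-1} converts local zeros into an approximate zero of a {\it finite} system of equations over $A$, to which Hensel's lemma applies. The steps are as follows.

\begin{itemize}\itemsep0.5em
\item We cover the boundary of the Riemann--Zariski space of $F$ by open sets on which the forms have approximate zeros. We colour these sets with $n$ colours, so that sets of the same colour are disjoint. Coloured coverings are a standard tool of dimension theory, see \cite{Ost}, and their existence here is a variant of Berkovich's bound \cite[Theorem 3.2.6]{Ber} on the topological dimension of analytic spaces.

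\item We use Zariski's quasi-compactness theorem to spread out these data to a projective model. Approximate zeros of the same colour glue for trivial reasons. As a result, a sum of $n^2$ of the forms has a global approximate zero with a controlled Jacobian ideal.

\item We multiply these approximate zeros by suitable monomials of large degree. With boundedly many summands, the differential becomes surjective on global sections, and Hensel's lemma in $A$ gives an exact zero. This step plays the role of the dimension count of Tsen and Lang. The way we balance the error against the square of the Jacobian ideal is familiar from the approximation theorems of J.-C.\ Tougeron and R.\ Elkik, see \cite{Elk}.

\item We deduce Theorem~\ref{intro-2} by induction on $n$. If the residue characteristic divides $e$, we need a uniform bound for $\phi_e$ of certain non-discretely valued fields of mixed characteristic. We obtain it from the polynomial growth of Hilbert--Samuel functions, combined with the method of contracting variables used in \cite{Bra} and \cite{DL}.
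\end{itemize}

The passage from diagonal forms to arbitrary systems is due to Brauer \cite{Bra}, and the passage to Brauer groups uses an argument of E.\ Matzri \cite{Mtz} that we recall in Appendix~\ref{symbols}.

\section{Terminology}

\begin{defn}\label{def-forms} A {\it form} over a field $E$ is a homogeneous polynomial $\Phi\in E[x_1,\dots,x_N]$. It is {\it isotropic} if it has a zero in $E^N\setminus\{0\}$, and {\it anisotropic} otherwise. It is {\it smooth} if $\Phi$ and its partial derivatives $\partial_l\Phi$ have no common non-trivial zero over an algebraic closure of $E$. It is {\it diagonal} if $\Phi=\sum a_lx_l^e$.
\end{defn}

A diagonal form with non-zero coefficients is smooth if $e\neq 0$ in $E$. We have $\phi_1(E)=1$, and $\phi_{e'}(E)\leq\phi_e(E)$ whenever $e'$ divides $e$. If $E$ has characteristic $p$, then $\phi_p(E)=[E:E^p]$.

\begin{lemma}\label{systems} Suppose that $\phi_e(E)\leq\phi$. Then any $R$ diagonal forms of degree $e$ in at least $(\phi+1)^R$ variables have a common non-trivial zero over $E$.
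\end{lemma}
\begin{proof}
Choose $(\phi+1)^{R-1}$ disjoint groups of $\phi+1$ variables, and a non-trivial zero of the first form supported on each group. The first form vanishes on the span of these vectors, and the other forms restrict to diagonal forms on it. We conclude by induction on $R$.
\end{proof}

For a valuation ring $V$, we write $\kappa(V)$ for the residue field, $\Gamma_V$ for the value group, $\rk_\Q V$ for the dimension of $\Gamma_V\otimes\Q$, and $V^h$ for the henselization. We recall that $V^h$ has the same residue field and value group as $V$. Localizations of a henselian valuation ring at prime ideals, and its quotients by prime ideals, are again henselian \cite[Corollary 4.1.4]{EP}.

\begin{lemma}\label{springer} Let $V$ be a henselian valuation ring with fraction field $E$, and suppose that $e$ is invertible in $V$. Then $\phi_e(E)\leq e^{\rk_\Q V}\phi_e(\kappa(V))$.
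\end{lemma}
\begin{proof}
The group $\Gamma_V/e\Gamma_V$ has at most $e^{\rk_\Q V}$ elements. Hence a diagonal form in more than $e^{\rk_\Q V}\phi_e(\kappa(V))$ variables has, after rescaling the form and the variables, a subform with unit coefficients in more than $\phi_e(\kappa(V))$ variables. Its reduction is smooth and isotropic, so Hensel's lemma applies.
\end{proof}

For the rest of the paper, $(A,\m,k)$ is a noetherian henselian local domain that is not a field.

\begin{defn} An {\it $A$-field} is a field $E$ with a ring homomorphism $A\to E$. If $\p$ is the kernel of this homomorphism, we put
\[
\delta(E)=\dim A/\p+\trdeg(E/\kappa(\p)).
\]
We only consider $A$-fields with $\delta(E)<\infty$. The {\it Riemann--Zariski space} $\RZ(E)$ is the set of valuation rings of $E$ that contain the image of $A$. A basis of its topology is given by the sets $\RZ(E;S)=\{V : S\subset V\}$, where $S\subset E$ is finite.
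\end{defn}

The space $\RZ(E)$ is quasi-compact by a theorem of Zariski \cite[Theorem 10.5]{Mat}.

\begin{lemma}\label{dimension} Let $E$ be an $A$-field.
\begin{enumerate}
\item For $V\in\RZ(E)$, we have $\rk_\Q V+\delta(\kappa(V))\leq\delta(E)$.
\item Let $B\subset E$ be a local $A$-subalgebra essentially of finite type, with residue field $l$. Then $\dim B+\delta(l)\leq\delta(E)$.
\item Suppose that $A$ is excellent, that $E$ has characteristic $p$, and that $[k:k^p]\leq p^r$. Then $[E:E^p]\leq p^{\delta(E)+r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\p$ be the kernel of $A\to E$, and let $\q\subset A$ be the preimage of the maximal ideal of $V$ (resp.\ of $B$). We put $h=\dim (A/\p)_\q$, so that $h+\dim A/\q\leq\dim A/\p$. Abhyankar's inequality \cite[Theorem 1]{Abh} for the restriction of $V$ to $\kappa(\p)$, together with \cite[Ch.\ VI, \S10, n.\ 3]{Bou}, gives
\[
\rk_\Q V+\trdeg(\kappa(V)/\kappa(\q))\leq h+\trdeg(E/\kappa(\p)).
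\]
This proves (1). The dimension inequality \cite[Theorem 15.5]{Mat} bounds $\dim B+\trdeg(l/\kappa(\q))$ by the same quantity, which proves (2).

In a field extension of transcendence degree $d$, the degree $[E:E^p]$ grows at most by the factor $p^d$. So it suffices to prove (3) for $E=\kappa(\p)$. Let $E'$ be the residue field of the completion of $A/\p$ at a minimal prime. By Cohen's structure theorem, $E'$ is finite over $k((x_1,\dots,x_s))$ with $s\leq\dim A/\p$, so $[E':E'^p]\leq p^{s+r}$. The extension $E'/E$ is separable because $A$ is excellent, and therefore $[E:E^p]\leq[E':E'^p]$.
\end{proof}

\begin{defn} Let $F$ be a finitely generated extension of $\Frac(A)$. A {\it model} of $F$ is an integral projective $A$-scheme $X$ with function field $F$. We denote its closed fiber by $X_k$. For a section $T$ of a line bundle on $X$, we denote by $X_T$ the open set where $T$ does not vanish.
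\end{defn}

Sending a valuation ring to its center defines a continuous surjection $\RZ(F)\to X$. All closed points of $X$ lie in $X_k$, so the only open subset containing $X_k$ is $X$ itself. Since $\m\neq 0$, Lemma~\ref{dimension}(2) shows that $\dim X_k\leq\delta(F)-1$.

\begin{lemma}\label{sections} Let $X$ be a model of $F$, let $n=\delta(F)$, let $\LL$ be an ample line bundle, and let $U\subset X$ be open. Then there are an integer $b\geq1$ and sections $T_1,\dots,T_n\in\rH^0(X,\LL^b)$ such that
\[
U\cap X_k\subset X_{T_1}\cup\dots\cup X_{T_n}\subset U.
\]
\end{lemma}
\begin{proof}
By ampleness and homogeneous prime avoidance, for any finite subset of $U$ there is a section of a positive power of $\LL$ that vanishes on $X\setminus U$ and at no point of this subset. We choose $T_l$ in this way, for the set of generic points of $(U\cap X_k)\setminus\bigcup_{l'<l}X_{T_{l'}}$. The dimension of the latter set drops at each step, so it is empty after $n$ steps. Finally, we replace the sections by powers of a common degree.
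\end{proof}

\section{Approximate Zeros Over the Riemann--Zariski Space}

The following notation is used in this section and in the next two.

\begin{setup}\label{setup} We fix a finitely generated extension $F$ of $\Frac(A)$, put $n=\delta(F)$, and fix smooth forms $\Phi_1,\dots,\Phi_M$ of degree $e\geq 2$ over $F$. We assume that each $\Phi_j$ is isotropic over $\Frac(V^h)$ for every $V\in\RZ(F)$ with $V\neq F$. We choose a model $X$ and an invertible ideal sheaf $\I\subset\m\O_X$, with zero locus $D$, such that
\begin{itemize}\itemsep0.3em
\item the coefficients of all the $\Phi_j$ are global sections of $\I^{-1}$;
\item for $x\in X\setminus D$, the reduction of each $\Phi_j$ is a smooth form over $\kappa(x)$.
\end{itemize}
We denote by $\fZ\subset\RZ(F)$ the preimage of $D$. It is closed, hence quasi-compact.
\end{setup}

To construct $(X,\I)$, we start with any model. There is a dense open subset on which the coefficients are regular and the reductions are smooth; let $\I_0$ be the ideal of its complement. We blow up $\m\I_0$, and take for $\I$ a large power of the resulting invertible ideal. Note that $X_k\subset D$ as sets. We are free to replace $X$ by a model $X'$ that dominates it, and $\I$ by $\I\O_{X'}$. This does not change $\fZ$. \smallskip

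Let $V\in\fZ$, and let $\pi$ be a generator of $\I$ at the center of $V$. It is a non-zero element of the maximal ideal of $V$. For $f\in F$, we define
\[
\nu_V(f)=\sup\{a/b \ :\ a\in\Z,\ b\in\Z_{\geq1},\ f^b\in\pi^aV\}\in[-\infty,\infty].
\]
In other words, $\nu_V(f)$ is the ratio of the values of $f$ and $\pi$, up to an infinitesimal error. The following properties are immediate from the definition.
\begin{itemize}\itemsep0.3em
\item We have $\nu_V(1/f)=-\nu_V(f)$ for $f\neq0$. If $\nu_V(f)>a$ for an integer $a$, then $f\in\pi^aV$.
\item The valuation ring $V[1/\pi]$ is the set where $\nu_V>-\infty$, and its units are the elements where $\nu_V$ is finite. The function $\nu_V$ induces a real valuation on the residue field of $V[1/\pi]$, and $\nu_V(\pi)=1$.
\item The group of finite values of $\nu_V$ is a subquotient of $\Gamma_V$. By Lemma~\ref{dimension}(1), its rational rank is at most $n$.
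\end{itemize}
Moreover, for fixed $f$ the function $V\mapsto\nu_V(f)$ is continuous on $\fZ$. Indeed, $\pi$ can be chosen locally constant in $V$, so $\{\nu_V(f)>\rho\}$ is locally a union of the open sets $\{f^b/\pi^a\in V\}$. For $f\neq 0$, the set $\{\nu_V(f)<\rho\}$ equals $\{\nu_V(1/f)>-\rho\}$.

\begin{defn}\label{def-good} Let $\Phi$ be one of the forms $\Phi_j$, say in $N$ variables, and let $c\geq1$ be an integer. A vector $z\in F^N$ is {\it $c$-good for $\Phi$ at $V\in\fZ$} if
\[
\min_l\nu_V(z_l)>0,\qquad \min_l\nu_V(\partial_l\Phi(z))<c,\qquad \nu_V(\Phi(z))>2c+2.
\]
\end{defn}

\begin{lemma}\label{uniform} There is an integer $c\geq 1$ such that every $\Phi_j$ has a $c$-good vector at every point of $\fZ$.
\end{lemma}
\begin{proof}
We fix $\Phi=\Phi_j$. Its coefficients satisfy $\nu_V\geq-1$ for all $V\in\fZ$. \smallskip

{\it Step 1. At each $V\in\fZ$ there is a $c$-good vector for some $c$.} Replacing $V$ by its localization at the prime ideal $\sqrt{\pi V}$ does not change $\nu_V$. After this replacement, the local rings $V/\pi^aV$ have dimension zero. They are therefore henselian, and $V/\pi^aV=V^h/\pi^aV^h$ for all $a\geq 1$. We extend $\nu_V$ to $\Frac(V^h)$ by the same formula.

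By assumption, $\Phi$ has a zero $\zeta\in(V^h)^N$ with some coordinate equal to $1$. The valuation ring $V^h[1/\pi]$ is centered in $X\setminus D$, so the reduction of $\Phi$ modulo its maximal ideal is smooth. Hence $\partial_l\Phi(\zeta)$ is a unit of $V^h[1/\pi]$ for some $l$. We choose $c\geq 1$ with $\nu_V(\partial_l\Phi(\pi\zeta))<c$. Then any $z\in V^N$ congruent to $\pi\zeta$ modulo $\pi^{2c+4}$ is $c$-good at $V$. \smallskip

{\it Step 2. If there is a $c$-good vector at $V$, then there is a $c'$-good vector at $V$ for every $c'\geq c$.} Suppose that the coordinates of $z$ have positive values, that $\nu_V(\partial_l\Phi(z))<c$, and that $\nu_V(\Phi(z))>r$ for some $r\geq2c+2$. We put $h=\Phi(z)/\partial_l\Phi(z)$, so that $\nu_V(h)>r-c\geq c+2$. Let $z'$ be obtained from $z$ by subtracting $h$ from the $l$-th coordinate. Its coordinates have positive values, and Taylor's formula gives
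\[
\nu_V(\Phi(z'))\geq2\nu_V(h)-1>r+1,\qquad
\nu_V\big(\partial_l\Phi(z')-\partial_l\Phi(z)\big)\geq\nu_V(h)-1>c.
\]
So $z'$ satisfies the same conditions with $r+1$ in place of $r$. We repeat this until $r\geq 2c'+2$. \smallskip

{\it Step 3. End of the proof.} The set of points at which a given vector is $c$-good is open. By Step~1 and quasi-compactness, finitely many such sets cover $\fZ$. By Step~2, every sufficiently large $c$ works for $\Phi$ at all points. There are only finitely many forms, so the lemma follows.
\end{proof}

We have no control over the number of good vectors needed to cover $\fZ$. The next lemma is what makes the final bound independent of the forms. We call a subset of $\fZ$ {\it wide} if it is a finite intersection of sets of the form $\{V:\nu_V(f)>a\}$, with $f\in F$ and $a\in\Z$.

\begin{lemma}\label{colouring} Any covering of $\fZ$ by wide subsets has a finite open refinement $\{\fU_{i,\beta}\}$, where $1\leq i\leq n$, such that $\fU_{i,\beta}\cap\fU_{i,\beta'}=\varnothing$ for $\beta\neq\beta'$.
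\end{lemma}
\begin{proof}
We may assume that the covering is finite. Let $f_1,\dots,f_s$ be the functions that define its members, and let $R$ be an integer greater than the absolute values of all the thresholds $a$. We consider the continuous map
\[
\lambda\colon\fZ\to\R^s,\qquad \lambda_l(V)=\max\big(-R,\min(R,\nu_V(f_l))\big).
\]
Each member of the covering is the preimage of an open subset of $\R^s$, and these open subsets cover the compact set $\lambda(\fZ)$. So there is a rational number $\epsilon>0$ such that every open cube of side $\epsilon$ that meets $\lambda(\fZ)$ lies in one of them.

We choose real numbers $\theta_1,\dots,\theta_n$ such that $1,\theta_1,\dots,\theta_n$ are linearly independent over $\Q$. For each $i$, the set of points of $\R^s$ with no coordinate in $\theta_i+\epsilon\Z$ is a disjoint union of open cubes of side $\epsilon$. We define the $\fU_{i,\beta}$ to be the preimages of the finitely many such cubes that meet $\lambda(\fZ)$.

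It remains to check that these sets cover $\fZ$. Suppose that $V$ lies in none of them. Then for each $i$ there is an index $l$ with $\lambda_l(V)\in\theta_i+\epsilon\Z$. This number is irrational, so it equals $\nu_V(f_l)$. Thus the $\Q$-span of the finite values of $\nu_V$ contains $1,\theta_1,\dots,\theta_n$. This is impossible, since its dimension is at most $n$.
\end{proof}

\section{Approximate Zeros Over Projective Models}

We keep Setup~\ref{setup}, and we fix $c$ as in Lemma~\ref{uniform}. For a form $\Phi$ and a vector $z$ of functions on an open subset of $X$, we denote by $J_\Phi(z)$ the fractional ideal generated by the $\partial_l\Phi(z)$. We use the same notation when $z$ is a vector of sections of a line bundle $\LL$. For our forms, $J_\Phi(z)$ is then a coherent subsheaf of $\I^{-1}\LL^{e-1}$.

\begin{lemma}\label{spread} After replacing $X$ by a model that dominates it, there is an open covering $X=U_1\cup\dots\cup U_n$ with the following property. For every $j$, and every affine open subset $W$ contained in some $U_i$, there is a vector $z$ with coordinates in $\O_X(W)$ such that
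\begin{enumerate}
\item $\Phi_j(z)\in\I^{2c+2}(W)$;
\item $\I^c\subset J_{\Phi_j}(z)$ at every point of $W\cap D$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it Step 1. We choose a coloured covering.} By Lemma~\ref{uniform}, each point of $\fZ$ lies in a wide subset on which every $\Phi_j$ has a fixed $c$-good vector. Lemma~\ref{colouring} gives a refinement $\{\fU_{i,\beta}\}$ of this covering, and vectors $z_{j,i,\beta}$ that are $c$-good for $\Phi_j$ at all points of $\fU_{i,\beta}$. \smallskip

{\it Step 2. We spread it out to a model.} Let $V\in\fU_{i,\beta}$. We choose an affine neighborhood $\Omega$ of its center on which $\I$ has a generator $\pi$. We then choose a finite set $S\subset V$ such that $\RZ(F;S)\cap\fZ\subset\fU_{i,\beta}$, and such that $S$ contains
\begin{itemize}\itemsep0.3em
\item a set of generators of the $A$-algebra $\O_X(\Omega)$;
\item for each $j$, the coordinates of $z=z_{j,i,\beta}$, the element $\Phi_j(z)/\pi^{2c+2}$, and the element $\pi^c/\partial_l\Phi_j(z)$ for some $l$.
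\end{itemize}
This is possible by Definition~\ref{def-good}. Finitely many of the sets $\RZ(F;S)$ cover $\fZ$; each of them comes with an index $(i,\beta)$. We replace $X$ by the closure of its generic point in $X\times_A\prod_f\P^1_A$, where $f$ runs over the elements of these finitely many sets $S$.

Let $X(S)$ be the open subset of the new model on which all elements of $S$ are regular. Its preimage in $\RZ(F)$ is $\RZ(F;S)$. In particular, $X(S)$ maps into $\Omega$, so $\pi$ generates $\I$ on it. We define $U_{i,\beta}$ as the union of those $X(S)$ that have index $(i,\beta)$. On $U_{i,\beta}$, the vector $z_{j,i,\beta}$ is regular and
\begin{equation}\label{eq-local}
\Phi_j(z_{j,i,\beta})\in\I^{2c+2},\qquad \I^c\subset J_{\Phi_j}(z_{j,i,\beta}).
\end{equation}
The sets $U_{i,\beta}$ cover $D\supset X_k$, and hence they cover $X$. Since $\fZ\to D$ is surjective, we have $U_{i,\beta}\cap U_{i,\beta'}\cap D=\varnothing$ for $\beta\neq\beta'$. \smallskip

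{\it Step 3. We glue the vectors of one colour.} We put $U_i=\bigcup_\beta U_{i,\beta}$. The sheaf $\O_X/\I^{2c+3}$ is supported on $D$, so for fixed $i$ and $j$ the vectors $z_{j,i,\beta}$ glue to a vector of sections of this sheaf over $U_i$. Over an affine open subset $W\subset U_i$, it lifts to a vector $z$ of regular functions.

At a point of $W\cap D\cap U_{i,\beta}$, the values of $\Phi_j$ and of its partial derivatives at $z$ and at $z_{j,i,\beta}$ agree modulo $\I^{2c+2}$. So (\ref{eq-local}) gives $\Phi_j(z)\in\I^{2c+2}$ and $\I^c\subset J_{\Phi_j}(z)+\I^{2c+2}$ at this point. Nakayama's lemma yields (2). At the points of $W\setminus D$, condition (1) only says that $\Phi_j(z)$ is regular, which is clear.
\end{proof}

\begin{prop}\label{approximate} On the model $X$ of Lemma~\ref{spread}, there are an ample line bundle $\LL$ and sections $S_1,\dots,S_n\in\rH^0(X,\LL)$ without common zeros, with the following property. Let $\Psi$ be the sum, in disjoint sets of variables, of any $n^2$ of the forms $\Phi_j$. Then there is a vector $w$ with coordinates in $\rH^0(X,\LL)$ such that
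\[
\Psi(w)\in\rH^0(X,\I^{2c+2}\LL^e)\qquad\text{and}\qquad \I^c\LL^{e-1}\subset J_\Psi(w).
\]
\end{prop}
\begin{proof}
We apply Lemma~\ref{sections} to $U_1,\dots,U_n$ and to $X$, and we pass to powers of a common degree. This gives an ample line bundle $\LL_0$ with sections $T_{i,l}$ and $S_{0,l}$, for $1\leq i,l\leq n$, such that $X_{T_{i,l}}\subset U_i$, the $n^2$ sets $X_{T_{i,l}}$ cover $X_k$, and the $S_{0,l}$ have no common zeros.

The sets $X_{T_{i,l}}$ are affine. Let $z^{j,i,l}$ be a vector on $X_{T_{i,l}}$ as in Lemma~\ref{spread} for the form $\Phi_j$ (the zero vector if this set is empty). A section of a coherent sheaf over $X_T$ extends to $X$ after multiplication by a power of $T$. So, for $a$ large enough and all $j,i,l$, the coordinates of
\[
w^{j,i,l}=T_{i,l}^a\,z^{j,i,l}
\]
are global sections of $\LL_0^a$, and $\Phi_j(w^{j,i,l})=T_{i,l}^{ae}\Phi_j(z^{j,i,l})$ is a global section of $\I^{2c+2}\LL_0^{ae}$. We put $\LL=\LL_0^a$ and $S_l=S_{0,l}^a$.

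Now we label the summands of $\Psi$ as $\Phi_{j(i,l)}$ with $1\leq i,l\leq n$, and we let $w$ be the vector whose component in the variables of $\Phi_{j(i,l)}$ is $w^{j(i,l),i,l}$. The first condition holds for each summand separately. The second one can be checked at closed points. A closed point lies in $X_k\subset D$ and in some $X_{T_{i,l}}$, and there the partial derivatives of $\Phi_{j(i,l)}$ already suffice by Lemma~\ref{spread}(2).
\end{proof}

\section{The Local-Global Principle}

Proposition~\ref{approximate} controls the image of the differential of $\Psi$ as a map of sheaves. To apply Hensel's lemma, we need to control it on global sections. We achieve this by using several forms $\Psi$ at once.

\begin{thm}\label{local-global} In Setup~\ref{setup}, suppose that $M\geq M(n,e)$. Then the sum $\Phi_1+\dots+\Phi_M$, taken in disjoint sets of variables, is isotropic over $F$.
\end{thm}
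\begin{proof}
We put $t=(e-1)(n-1)+1$ and $\Sigma=\{\mu\in\N^n : |\mu|=t\}$. Then $M(n,e)=n^2\cdot\#\Sigma$. We may assume that $M=M(n,e)$, and we write our form as $\Phi=\sum_{\mu\in\Sigma}\Psi_\mu$, where each $\Psi_\mu$ is a sum of $n^2$ of the $\Phi_j$. Let $X$, $\LL$, $S_1,\dots,S_n$ be as in Proposition~\ref{approximate}, and let $w_\mu$ be the vector that it provides for $\Psi_\mu$. We put
\[
\J=\I^{2c+1},\qquad G_b=\rH^0(X,\J\LL^b).
\]
For a large integer $m$, to be chosen below, we consider the vector
\[
v=(S^{m\mu}w_\mu)_{\mu\in\Sigma}
\]
with coordinates in $\rH^0(X,\LL^{1+tm})$. From now on, $b=e(1+tm)$. \smallskip

{\it Step 1. For large $m$, we have $\Phi(v)\in\m G_b$.} The section $\Phi(v)=\sum_\mu S^{em\mu}\Psi_\mu(w_\mu)$ belongs to $\I^{2c+2}\LL^b\subset\m\J\LL^b$. Generators of $\m$ define a surjection from a finite sum of copies of $\J$ onto $\m\J$. By Serre's vanishing theorem, it is surjective on global sections after twisting by $\LL^b$ for large $b$. Thus $\rH^0(X,\m\J\LL^b)=\m G_b$. \smallskip

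{\it Step 2. For large $m$, we have $G_b=\sum_{\mu\in\Sigma}S^{(e-1)m\mu}\,G_{e+tm}$.} The sections $S_l$ define a proper morphism $X\to\P^{n-1}_A$ under which $\O(1)$ pulls back to $\LL$. Hence $\bigoplus_{a\geq0}G_a$ is a finitely generated graded module over $A[S_1,\dots,S_n]$ by \cite[III, 2.3.2]{EGA}. Suppose that it is generated in degrees at most $g$, and let $m\geq g$. Then $G_b$ is spanned over $A$ by elements $S^\lambda\gamma$ with $\gamma$ homogeneous and $|\lambda|\geq b-g\geq(et-1)m$. For such $\lambda$,
\[
\sum_{l=1}^n\left\lfloor\frac{\lambda_l}{(e-1)m}\right\rfloor>\frac{|\lambda|}{(e-1)m}-n\geq\frac{et-1}{e-1}-n=t-1.
\]
So there is $\mu\in\Sigma$ with $(e-1)m\mu_l\leq\lambda_l$ for all $l$. This proves the claim, because $b-(e-1)tm=e+tm$. \smallskip

{\it Step 3. The image of the differential at $v$ contains $G_b$.} Let $N_\mu$ be the number of variables of $\Psi_\mu$. The differential of $\Psi_\mu$ at $w_\mu$ defines a map of sheaves
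\[
d_\mu\colon(\I^{c+1})^{\oplus N_\mu}\to\I^{c}\LL^{e-1},\qquad \xi\mapsto\sum_l\partial_l\Psi_\mu(w_\mu)\,\xi_l.
\]
Its image $\I^{c+1}J_{\Psi_\mu}(w_\mu)$ contains $\J\LL^{e-1}$. Let $\E_\mu=d_\mu^{-1}(\J\LL^{e-1})$. This coherent sheaf does not depend on $m$ and surjects onto $\J\LL^{e-1}$. By Serre's theorem again, the map
\[
d_\mu\colon\rH^0(X,\E_\mu\otimes\LL^{1+tm})\to G_{e+tm}
\]
is surjective for large $m$. By homogeneity, the differential of $\Psi_\mu$ at $S^{m\mu}w_\mu$ is $S^{(e-1)m\mu}d_\mu$.

We now fix $m$ large enough for all of the above, and we choose generators $\gamma_1,\dots,\gamma_s$ of the finite $A$-module $G_b$. By Step~2, there are vectors $\xi_1,\dots,\xi_s$ with coordinates in $\rH^0(X,\I^{c+1}\LL^{1+tm})$ such that the differential of $\Phi$ at $v$ sends $\xi_i$ to $\gamma_i$. \smallskip

{\it Step 4. We apply Hensel's lemma.} For indeterminates $y_1,\dots,y_s$, we have
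\[
\Phi\Big(v+\sum_i y_i\xi_i\Big)=\Phi(v)+\sum_iy_i\gamma_i+\sum_{2\leq|\alpha|\leq e}y^\alpha h_\alpha.
\]
Each $h_\alpha$ is a sum of products of one coefficient of $\Phi$ and $e$ coordinates of the vectors $v,\xi_1,\dots,\xi_s$, at least two of which come from the $\xi_i$. So $h_\alpha$ is a global section of $\I^{-1}\I^{2c+2}\LL^b$, that is, $h_\alpha\in G_b$. We expand $\Phi(v)$ and the $h_\alpha$ in terms of the generators $\gamma_i$. By Step~1, this gives
\[
\Phi\Big(v+\sum_i y_i\xi_i\Big)=\sum_{i=1}^s\big(a_i+y_i+P_i(y)\big)\gamma_i,
\]
where $a_i\in\m$ and $P_i\in(y_1,\dots,y_s)^2A[y_1,\dots,y_s]$. Modulo $\m$, the system of $s$ equations $a_i+y_i+P_i(y)=0$ has the solution $y=0$, and its Jacobian matrix there is the identity. Since $A$ is henselian, the system has a solution $y\in\m^{\oplus s}$. Then $v'=v+\sum y_i\xi_i$ satisfies $\Phi(v')=0$. \smallskip

{\it Step 5. The zero $v'$ is non-trivial.} Suppose that $v'=0$. Then the coordinates of $v$ are sections of $\m\I^{c+1}\LL^{1+tm}$. We choose a closed point $x\in X$ and an index $l$ with $S_l(x)\neq0$, and we take $\mu\in\Sigma$ with $\mu_l=t$. Since $S^{m\mu}$ is invertible at $x$, the coordinates of $w_\mu$ lie in $\m\I^{c+1}\LL$ at $x$. The partial derivatives of $\Psi_\mu$ are forms of degree $e-1\geq1$ with coefficients in $\I^{-1}$. Hence at $x$ we have
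\[
\I^c\LL^{e-1}\subset J_{\Psi_\mu}(w_\mu)\subset\m\,\I^c\LL^{e-1}.
\]
This contradicts Nakayama's lemma, as $x\in X_k$. Thus $v'\neq0$, and a trivialization of $\LL$ at the generic point turns $v'$ into a non-trivial zero of $\Phi$ over $F$.
\end{proof}

\section{Diagonal Forms of Degree Prime to the Residue Characteristic}

In order to argue by induction, we treat the field $F$ together with the residue fields of its valuations.

\begin{setup}\label{setup-2} We fix integers $n\geq1$, $e\geq2$ and $\phi$ such that $\phi_e(E)\leq\phi$ for all extensions $E/k$ of transcendence degree at most $n-1$. We call an $A$-field $E$ {\it admissible} if either $\delta(E)\leq n-1$, or $\delta(E)=n$ and the image of $\m$ in $E$ is non-zero.
\end{setup}

The field $F$ of Theorem~\ref{intro-2} is admissible, and so are its algebraic extensions.

\begin{thm}\label{tame} In Setup~\ref{setup-2}, suppose that $e$ is invertible in $k$. Let $0\leq d\leq n$, and let $E$ be an admissible $A$-field with $\delta(E)\leq d$. Then
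\[
\phi_e(E)<b_d:=(\phi+1)\,e^d\prod_{j=1}^dM(j,e).
\]
\end{thm}
\begin{proof}
We argue by induction on $d$. Let $\p$ be the kernel of $A\to E$. If $\p=\m$, then $\phi_e(E)\leq\phi$ by assumption; this includes the case $d=0$. So we assume that $\p\neq\m$.

Consider a diagonal form of degree $e$ in $b_d$ variables over $E$. We may assume that its coefficients are non-zero, and that they generate $E$ over $\kappa(\p)$. Let $V\in\RZ(E)$ be different from $E$, and put $\rho=\rk_\Q V\geq1$. By Lemma~\ref{dimension}(1), we have $\delta(\kappa(V))\leq d-\rho$; in particular, $\kappa(V)$ is admissible. Lemma~\ref{springer} and the induction hypothesis give
\[
\phi_e(\Frac(V^h))\leq e^\rho\phi_e(\kappa(V))<e^\rho b_{d-\rho}\leq e\,b_{d-1}.
\]
Since $b_d=M(d,e)\cdot e\,b_{d-1}$, our form is a sum of $M(d,e)$ smooth diagonal forms in $e\,b_{d-1}$ variables each. We have just seen that they are isotropic over all the fields $\Frac(V^h)$. As $M(d,e)\geq M(\delta(E),e)$, Theorem~\ref{local-global} for the ring $A/\p$ shows that the sum is isotropic over $E$.
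\end{proof}

\section{Diagonal Forms of Arbitrary Degree}

In this section, we work in Setup~\ref{setup-2} and assume that $A$ is excellent and that $k$ has characteristic $p$ dividing $e$. We write
\[
e=qe',\qquad q=p^a,\qquad p\nmid e'.
\]
We have $[k:k^p]=\phi_p(k)\leq\phi$, and we define $r$ by $[k:k^p]=p^r$. Setup~\ref{setup-2} also holds for $e'$ if $e'\geq 2$. So there is an integer $\phi'\geq 1$, depending only on $n$, $e$ and $\phi$, such that
\[
\phi_{e'}(E)\leq\phi'\quad\text{for all admissible $A$-fields $E$}.
\]
This follows from Theorem~\ref{tame} if $e'\geq2$, and it is trivial if $e'=1$. \smallskip

Lemma~\ref{springer} is not available for valuations of residue characteristic $p$. We replace it by the following statement, whose proof is given in Section~\ref{proof-local}.

\begin{lemma}\label{local-wild} Let $H$ be an $A$-field of characteristic $0$ with $\delta(H)\leq n$. Suppose that $\RZ(H)$ contains a henselian valuation ring of rank $1$ and residue characteristic $p$. Then $\phi_e(H)$ is bounded in terms of $n$, $e$ and $\phi$.
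\end{lemma}

\begin{thm}\label{wild} Under the assumptions of this section, $\phi_e(E)$ is bounded in terms of $n$, $e$ and $\phi$ for all admissible $A$-fields $E$.
\end{thm}
\begin{proof}
{\it Step 1. Fields of characteristic $p$.} By Lemma~\ref{dimension}(3), $E$ has a basis $(\xi_\lambda)$ over $E^q$ with at most $q^{n+r}$ elements. Given coefficients $a_i\in E$, we write $a_i=\sum_\lambda c_{i\lambda}^q\xi_\lambda$. Then
\[
\sum_ia_ix_i^e=\sum_\lambda\Big(\sum_ic_{i\lambda}x_i^{e'}\Big)^q\xi_\lambda.
\]
Lemma~\ref{systems} shows that $\phi_e(E)<(\phi'+1)^{q^{n+r}}$. \smallskip

{\it Step 2. Fields of characteristic $0$.} We argue by induction on $\delta(E)$; there are no such fields with $\delta(E)=0$. As in the proof of Theorem~\ref{tame}, we may assume that $E$ is finitely generated over $\kappa(\p)$, where $\p\neq\m$ is the kernel of $A\to E$. Diagonal forms with non-zero coefficients over $E$ are smooth. Hence, if $\phi_e(\Frac(V^h))<B$ for all $V\in\RZ(E)$ different from $E$, then $\phi_e(E)<M(n,e)B$ by Theorem~\ref{local-global}. So we only need to find such a bound $B$.

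If $\kappa(V)$ has characteristic $0$, we use Lemma~\ref{springer} and the induction hypothesis, since $\rk_\Q V\leq n$ and $\delta(\kappa(V))<\delta(E)$.

Suppose that $\kappa(V)$ has characteristic $p$. Then $V^h[1/p]$ is a henselian valuation ring of rational rank at most $n$. Its residue field $H$ has characteristic $0$, and $\delta(H)\leq n$ by Lemma~\ref{dimension}(1). The image in $H$ of the localization of $V^h$ at $\sqrt{pV^h}$ is a henselian valuation ring of rank $1$ and residue characteristic $p$, and it contains the image of $A$. Lemma~\ref{springer} gives $\phi_e(\Frac(V^h))\leq e^n\phi_e(H)$, and Lemma~\ref{local-wild} bounds the right-hand side.
\end{proof}

\section{Quadratic Forms, Systems of Forms and Brauer Groups}

In this section, $A$ is excellent, $F$ is an extension of $\Frac(A)$ of finite transcendence degree, and $n=\delta(F)$.

\begin{cor}\label{u-invariant} If $\operatorname{char}k\neq2$ and $u(E)\leq u$ for all extensions $E/k$ of transcendence degree at most $n-1$, then $u(F)<(n!)^2\,2^{n^2}(u+1)$. If $\operatorname{char}k=2$, $\operatorname{char}F=0$ and $[k:k^2]<\infty$, then $u(F)<\infty$.
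\end{cor}
\begin{proof}
We have $M(j,2)=j^2\binom{2j-1}{j-1}\leq j^24^{j-1}$, so $2^n\prod_{j=1}^nM(j,2)\leq(n!)^2\,2^{n^2}$. The first claim now follows from Theorem~\ref{tame}. In the second case, every extension $E/k$ of transcendence degree at most $n-1$ satisfies $\phi_2(E)=[E:E^2]\leq2^{n-1}[k:k^2]$, so Theorem~\ref{wild} applies.
\end{proof}

\begin{rmk}\label{three-variables} Known results improve the constant in low dimension. Let $A=\C[[x,y,z]]$. An $A$-field $E$ with $\delta(E)\leq2$ satisfies $u(E)\leq2^{\delta(E)}$. This follows from the Tsen--Lang theory if the image of $A$ has dimension at most $1$. Otherwise it follows from the theorem of \cite{COP} that quadratic forms of dimension at least $5$ are isotropic over finite extensions of $\C((x,y))$. By Lemma~\ref{springer}, all henselizations of $\Frac(A)$ occurring in Theorem~\ref{local-global} have $u$-invariant at most $8$. Since $M(3,2)=90$, we get $u(\C((x,y,z)))<9\cdot90=810$.
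\end{rmk}

\begin{cor}\label{brauer} Suppose that $k$ is strongly Brauer. Then
\begin{enumerate}
\item $F$ is strongly Brauer.
\item For all $s$ and $e$, there is an integer $N$ such that any $s$ forms of positive degree at most $e$ in at least $N$ variables over $F$ have a common non-trivial zero.
\item For each prime $\ell\neq\operatorname{char}F$, there is an integer $c$ such that $\operatorname{ind}(\alpha)$ divides $\operatorname{per}(\alpha)^c$ for all $\ell$-primary classes $\alpha\in\operatorname{Br}(F)$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), we apply Theorem~\ref{tame} and Theorem~\ref{wild} with $n+d$ in place of $n$ to the extensions of $F$ of transcendence degree at most $d$. Brauer's theorem \cite[Theorem A]{Bra} says that (2) holds over any field for which all the $\phi_e$ are finite.

For (3), let $c$ be a bound for $\phi_\ell$ on the finite extensions of $F$. Let $E$ be such an extension, and let $\alpha\in\operatorname{Br}(E)$ have period $\ell$. The field $E'=E(\mu_\ell)$ has degree prime to $\ell$ over $E$, and $\operatorname{Br}(E')[\ell]\cong K_2(E')/\ell$ by the Merkurjev--Suslin theorem \cite{MS}. By Lemma~\ref{length}, $\alpha_{E'}$ is a sum of at most $c$ classes of symbol algebras of degree $\ell$. So $\operatorname{ind}(\alpha)$ divides $\ell^c$. If $\alpha$ has period $\ell^j$ with $j\geq 2$, then by induction $\ell\alpha$ is split by an extension of degree dividing $\ell^{(j-1)c}$. Over that extension the period of $\alpha$ divides $\ell$, so $\operatorname{ind}(\alpha)$ divides $\ell^{jc}$.
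\end{proof}

\begin{rmk} The proof of (3) only uses that $\phi_\ell$ is bounded on the extensions of $k$ of transcendence degree at most $n-1$. If $\ell=\operatorname{char}k$, this simply means that $[k:k^\ell]<\infty$.
\end{rmk}

\section{Proof of Lemma~\ref{local-wild}}\label{proof-local}

Let $\O\subset H$ be the given valuation ring, and let $v\colon H\to\R\cup\{\infty\}$ be its valuation, normalized by $v(p)=1$. The plan is to produce a fixed amount of cancellation in a diagonal form, and then to iterate until Hensel's lemma applies. We put $R=2q^{n+r}$.

\begin{lemma}\label{cancellation} Let $a_1,\dots,a_N\in\O^\times$ with $N>R$. Then there is a non-zero $y\in H^N$ such that
\[
v\Big(\sum_ia_iy_i^q\Big)\geq q\min_iv(y_i)+\tfrac12.
\]
\end{lemma}
\begin{proof}
Let $B$ be the localization, at the center of $\O$, of the $A$-subalgebra of $\O$ generated by the $a_i$. Let $l$ be its residue field, which has characteristic $p$. Parts (2) and (3) of Lemma~\ref{dimension} give
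\begin{equation}\label{eq-degree}
[l:l^q]\cdot q^{\dim B}\leq q^{n+r}.
\end{equation}
For a real number $\gamma\geq0$, we put $\fa_\gamma=\{f\in B:v(f)\geq\gamma\}$, and we let $h(\gamma)$ be the length of $B/\fa_\gamma$. The maximal ideal $\m_B$ is finitely generated, so $v\geq\epsilon$ on $\m_B$ for some $\epsilon>0$. Thus $\m_B^{\lceil\gamma/\epsilon\rceil}\subset\fa_\gamma$, and the theory of the Hilbert--Samuel function shows that $h(\gamma)=O(\gamma^{\dim B})$ as $\gamma\to\infty$. Also, $h(0)=0$ and $h(1)\geq1$.

Suppose that the lemma is false. We consider the map
\[
\psi_\gamma\colon\fa_\gamma^{\oplus N}\to\fa_{q\gamma}/\fa_{q\gamma+1},\qquad y\mapsto\sum_ia_iy_i^q.
\]
It is additive, because $(y+y')^q-y^q-y'^q\in p\,\fa_{q\gamma}$ for $y,y'\in\fa_\gamma$. The target is killed by $p$, so we can make it into a $B$-module by letting $f$ act as $f^q$. Then $\psi_\gamma$ is $B$-linear, and the target has length $[l:l^q]\cdot(h(q\gamma+1)-h(q\gamma))$.

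We put $\eta=1/(2q)$. An element of $\ker\psi_\gamma$ with $\min_iv(y_i)<\gamma+\eta$ would satisfy the conclusion of the lemma. So $\ker\psi_\gamma\subset\fa_{\gamma+\eta}^{\oplus N}$, and therefore
\[
N\big(h(\gamma+\eta)-h(\gamma)\big)\leq[l:l^q]\big(h(q\gamma+1)-h(q\gamma)\big).
\]
For an integer $T\geq1$, we sum these inequalities over $\gamma=0,\eta,\dots,T-\eta$. The intervals $[q\gamma,q\gamma+1)$ cover each point at most twice, so
\[
N\,h(T)\leq2\,[l:l^q]\,h(qT+1).
\]
We define $T_0=1$ and $T_{j+1}=qT_j+1$. Then $T_j=O(q^j)$, and
\[
\left(\frac{N}{2[l:l^q]}\right)^j\leq h(T_j)=O(q^{j\dim B}).
\]
Letting $j$ tend to infinity and using (\ref{eq-degree}), we get $N\leq R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{local-wild}]
We say that a diagonal form $\Phi=\sum a_ix_i^e$ with non-zero coefficients {\it has cancellation $\tau$} if there is a vector $x\neq0$ over $H$ with
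\[
v(\Phi(x))\geq\min_iv(a_ix_i^e)+\tau.
\]
We put $B_1=(\phi'+1)^R$ and $B_2=e^nB_1$. \smallskip

{\it Step 1. A form in $N=B_1$ variables with unit coefficients has cancellation $1/2$.} Note that $N>R$. We construct vectors $y^{(1)},\dots,y^{(N-R)}\in\O^N$ and distinct indices $i_1,\dots,i_{N-R}$ such that
\[
y^{(j)}_{i_j}=1,\qquad y^{(j)}_{i_1}=\dots=y^{(j)}_{i_{j-1}}=0,\qquad v\Big(\sum_ia_i\big(y^{(j)}_i\big)^q\Big)\geq\tfrac12.
\]
To get $y^{(j)}$, we apply Lemma~\ref{cancellation} to the $N-j+1>R$ indices different from $i_1,\dots,i_{j-1}$, and we divide the resulting vector by a coordinate of minimal value.

The reductions of the $y^{(j)}$ are linearly independent. So these vectors span a subspace $\Lambda\subset H^N$ of codimension $R$, and each $y=\sum c_jy^{(j)}\in\Lambda$ satisfies $\min_iv(y_i)=\min_jv(c_j)$. The difference
\[
\sum_ia_iy_i^q-\sum_jc_j^q\sum_ia_i\big(y_i^{(j)}\big)^q
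\]
has value at least $q\min_jv(c_j)+1$. Hence every $y\in\Lambda$ satisfies
\[
v\Big(\sum_ia_iy_i^q\Big)\geq q\min_iv(y_i)+\tfrac12.
\]
The condition $(x_1^{e'},\dots,x_N^{e'})\in\Lambda$ is a system of $R$ diagonal equations of degree $e'$. The field $H$ is admissible, so this system has a non-zero solution by Lemma~\ref{systems}. It is the required vector. \smallskip

{\it Step 2. A form in $B_2^j$ variables has cancellation $j/2$.} The value group $\Gamma$ of $\O$ has rational rank at most $n$. So, among any $B_2$ coefficients, there are $B_1$ whose values agree modulo $e\Gamma$. After rescaling the form and the variables, which does not affect cancellation, they are units. Thus the case $j=1$ follows from Step~1.

For $j>1$, we write $\Phi$ as a sum of $B_2$ forms $\Phi^{(s)}$ in $B_2^{j-1}$ variables each. By induction, we choose vectors $x^{(s)}$ exhibiting cancellation $(j-1)/2$ for them. If $\Phi^{(s)}(x^{(s)})=0$ for some $s$, we are done. Otherwise we apply the case $j=1$ to the form $\sum_s\Phi^{(s)}(x^{(s)})\,t_s^e$, and we get a vector $(t_s)$. Then the vector $(t_sx^{(s)})_s$ exhibits cancellation $j/2$ for $\Phi$. \smallskip

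{\it Step 3. A form in $B_2^{4a+1}$ variables is isotropic.} Recall that $v(e)=a$. By Step~2, there are a vector $x$ and an index $i$ with $x_i\neq0$ and $\Phi(x)=\varepsilon\,a_ix_i^e$, where $v(\varepsilon)>2v(e)$. Since $\O$ is henselian, $1-\varepsilon=w^e$ for some $w\in\O^\times$. Replacing $x_i$ by $wx_i$ gives a non-trivial zero of $\Phi$. Thus $\phi_e(H)<B_2^{4a+1}$.
\end{proof}

\appendix

\section{Symbol Length}\label{symbols}

The following lemma is a variant of the argument that Matzri gives in \cite{Mtz} for $C_i$-fields. We include a proof because we need it under an assumption on diagonal forms only.

\begin{lemma}\label{length} Let $E$ be a field and let $e\geq2$. Then every element of $K_2(E)/e$ is a sum of at most $\phi_e(E)$ symbols.
\end{lemma}
\begin{proof}
We use the following consequences of bilinearity and of the Steinberg relation:
\[
\{s,t\}+\{a,b\}=\{as,b\}+\{s,t/b\},\qquad \{a,-a\}=0,\qquad \{a,b\}=\{a+b,-b/a\},
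\]
where $a+b\neq0$ in the last one. It suffices to shorten a sum $\sum_{i=1}^N\{a_i,b_i\}$ with $N>\phi_e(E)$. We define
\[
s_0=0,\qquad s_i=a_is_{i-1}+b_ix_i^e.
\]
Then $s_N$ is a diagonal form in $x_1,\dots,x_N$, and we choose a non-trivial zero $x$ of it. Let $f$ be the first index with $x_f\neq0$, so that $s_f\neq 0$. Let $g>f$ be the first subsequent index with $s_g=0$.

We claim that for $f\leq i<g$, the sum $\sum_{j=f}^i\{a_j,b_j\}$ is equal modulo $e$ to a symbol $\{s_i,t_i\}$ plus $i-f$ further symbols. For $i=f$, we have $\{a_f,b_f\}=\{s_f,a_f^{-1}\}$. For $f<i\leq g$, we have
\[
\{s_{i-1},t_{i-1}\}+\{a_i,b_i\}=\{a_is_{i-1},b_i\}+\{s_{i-1},t_{i-1}/b_i\}.
\]
If $x_i=0$, the first symbol on the right is $\{s_i,b_i\}$. If $x_i\neq0$, it equals $\{a_is_{i-1},b_ix_i^e\}$, whose two entries add up to $s_i$. For $i<g$, it is therefore of the form $\{s_i,t_i\}$, which proves the claim. For $i=g$, we necessarily have $x_g\neq0$, and this symbol vanishes. So the $g-f+1$ symbols with indices $f,\dots,g$ add up to a sum of $g-f$ symbols.
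\end{proof}

\end{document}
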